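\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbK}{\mathbb K}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Moduli of non-integrable area-preserving maps]{Analytic moduli of non-integrable area-preserving maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{37G05, 37J30, 37J40, 37C15}
\keywords{Birkhoff normal form, torus action, non-integrability, analytic classification}

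\begin{abstract}
Integrable analytic systems have convergent normalizations, but a typical system is not integrable, and one may ask whether its formal normal form still determines it. We show that for area-preserving maps at an elliptic fixed point with Bruno rotation number the answer is always negative. The formal class of \emph{every} non-integrable germ contains a Hilbert cube of pairwise non-conjugate analytic germs, and admits no complete Borel invariant of analytic conjugacy. In the real case all these germs are even $C^\infty$ conjugate to each other. It follows that a holomorphic area-preserving germ with Bruno rotation number is determined by its Birkhoff normal form if and only if this normal form is linear. The proof turns the divergent torus action associated with the map into a source of deformations, by a surgery along complex invariant curves.
\end{abstract}
\maketitle

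\section{Introduction}

We begin with the normal form theory needed to state our result. Let $z=(x,y)$ be coordinates on $\bbC^2$, and put $\Omega=dx\wedge dy$ and $I=xy$. By a \emph{germ over $\bbC$} we mean a holomorphic germ $(\bbC^2,0)\to(\bbC^2,0)$ which preserves $\Omega$. It is \emph{real}, or \emph{over $\bbR$}, if it commutes with $\iota(x,y)=(\bar y,\bar x)$. Real germs are the complexifications of the real-analytic area-preserving germs of the plane $\{y=\bar x\}$. We write $\bbK$ for $\bbR$ or $\bbC$, and conjugacies are area-preserving and defined over $\bbK$ unless we say otherwise. For a function or formal series $G$ of one variable, put
\begin{equation}
T_G(x,y)=\big(e^{iG(I)}x,\;e^{-iG(I)}y\big).
\end{equation}

Let $f$ be a germ with linear part $\Lambda=T_{2\pi\alpha}$, where the \emph{rotation number} $\alpha$ is irrational. Such germs are the return maps of nonresonant elliptic periodic orbits in two degrees of freedom. By Birkhoff \cite{Birkhoff}, there is a formal area-preserving map $\hat\varphi$ tangent to the identity such that
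\begin{equation}\label{eq:BNF}
\hat\varphi\circ f\circ\hat\varphi^{-1}=T_b,\qquad b\in\bbK[[I]],\quad b(0)=2\pi\alpha .
\end{equation}
The series $b$ is the \textbf{\textit{Birkhoff normal form}} of $f$. It is a complete invariant of formal conjugacy, and each of its coefficients depends continuously on a finite jet of $f$ (for fixed $\Lambda$). The formal function $I\circ\hat\varphi$ is intrinsic. It generates the \textbf{\textit{associated torus action}} of $f$ in the sense of Zung \cite{Zung02,Zung05}, which here is a formal circle action.

\begin{define}
The germ $f$ is \textbf{\textit{integrable}} if $\hat\varphi$ can be chosen convergent.
\end{define}

The name is justified by the theorems of Ito \cite{Ito} and Zung \cite{Zung02,Zung05}: systems with a complete set of analytic first integrals and symmetries have convergent normalizations. For vector fields, Zung \cite{ZungRat} has shown that meromorphic integrals and symmetries are enough. Integrable germs are therefore classified by their normal forms. But they are exceptional \cite{Zehnder}, and by P\'erez-Marco \cite{PM} and Krikorian \cite{Krikorian} even the series $b$ diverges in general.

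Divergence does not settle the classification problem. It says that $f$ is not analytically conjugate to $T_b$, but it leaves open whether two \emph{analytic} germs with the same normal form are analytically conjugate \emph{to each other}. This question also arises in inverse spectral theory, where the normal form is what one recovers from the spectrum \cite{Zelditch}. Recall that $\alpha$ is a \emph{Bruno number} if the denominators $q_n$ of its convergents satisfy $\sum q_n^{-1}\log q_{n+1}<\infty$; almost every $\alpha$ is one. For such $\alpha$, R\"ussmann \cite{Russmann} proved that $f$ is analytically linearizable if $b$ is constant. In the other direction, Bruno's examples \cite{Bruno} show that an analytic system can be formally, but not analytically, conjugate to a convergent normal form. They concern formal classes which contain an analytically normalizable system. We know of no earlier result on the formal class of a general germ $f$. Our main theorem applies to all non-integrable germs with Bruno rotation number, with no twist or genericity assumption.

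\begin{thm}\label{thm:main}
Let $f$ be a non-integrable germ over $\bbK$ with Bruno rotation number. There are a complex neighborhood $P$ of $0$ and a continuous family $(f_t)$, $t\in[0,1]^{\bbN}$, of germs over $\bbK$, holomorphic on $P$ and as close to $f$ on $P$ as we wish, such that $f_0=f$ and:

i) Every $f_t$ has the same Birkhoff normal form as $f$. If $\bbK=\bbR$, then $f_t$ is conjugate to $f$ by a local area-preserving $C^\infty$ diffeomorphism which is analytic outside the origin.

ii) If $t_n=t'_n$ for all large $n$, then $f_t$ and $f_{t'}$ are analytically conjugate.

iii) If $f_t$ and $f_{t'}$ are analytically conjugate, then $t_n-t'_n\to0$. For $\bbK=\bbR$ this holds even if the conjugacy does not preserve area.
\end{thm}

Thus there are infinitely many continuous moduli, and they cannot be described by any countable list of measurable invariants.

\begin{cor}\label{cor:moduli}
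Let $f$ be as in Theorem \ref{thm:main}. Its formal class, and its $C^\infty$ class if $\bbK=\bbR$, contains a continuous family, parametrized by the Hilbert cube, of pairwise analytically non-conjugate germs. No Borel map from this class to a Polish space is a complete invariant of analytic conjugacy.
\end{cor}

Here Borel refers to the Taylor coefficients. In particular there is no Borel way to select one convergent normal form in each analytic class. We also get a converse of R\"ussmann's theorem which is valid for each individual germ.

\begin{cor}\label{cor:rigid}
A germ over $\bbC$ with Bruno rotation number is determined up to analytic conjugacy by its Birkhoff normal form $b$ if and only if $b$ is constant.
\end{cor}

Smoothly conjugate analytic Anosov diffeomorphisms of the two-torus are analytically conjugate \cite{dlL}. One non-integrable elliptic point destroys this rigidity.

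\begin{cor}\label{cor:global}
Let $F$ be a real-analytic diffeomorphism of a closed surface, preserving an analytic area form. Suppose that $F$ has an elliptic periodic point whose return map is non-integrable with Bruno rotation number. Then there are continuum many analytic area-preserving diffeomorphisms of this surface which are $C^\infty$ conjugate to $F$, no two of which are analytically conjugate.
\end{cor}

Theorem \ref{thm:main} applies, for instance, to the area-preserving H\'enon map at any elliptic fixed point with Bruno rotation number and nonzero twist. Indeed its complex periodic points are isolated, which prevents integrability \cite{Moser60}.

The proof rests on two facts about the formal symmetries $\hat\varphi^{-1}T_G\hat\varphi$ which come from the associated torus action. First, if $f$ is not integrable, then very few of them converge (Lemma \ref{lem:sym}). Second, they are realized by true symmetries on thin complex tubes where the frequency is not real. We cut out such tubes and glue them back by one of these symmetries (Proposition \ref{prop:surgery}). Infinitely many surgeries, accumulating at the origin, change the analytic class and keep the smooth class.

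The surgery is modeled on Kodaira's logarithmic transformation \cite{Kodaira}. Gluing by partial symmetries is also how the moduli of parabolic germs and resonant saddles are realized \cite{Voronin,MR}, and deformations of analytic structures were used in conservative dynamics by Berger \cite{Berger}. Smooth equivalence without analytic equivalence is known in CR geometry \cite{KL}. For the absence of Borel invariants in smooth dynamics see \cite{FG,Kunde}.

\section{Symmetries of non-integrable germs}\label{sec:sym}

We write $P_r=\{|x|<r,\ |y|<r\}$. We will often work on the \emph{tubes}
\[
\cA(r,s)=\{(p,\theta)\in\bbC\times\bbC/2\pi\bbZ:\ |p|<r,\ |\Im\theta|<s\}.
\]
A holomorphic function $\omega(p)$ defines a \emph{shift} $\tau_\omega(p,\theta)=(p,\theta+\omega(p))$, and we put $\cA_\omega(r,s)=\cA(r,s)\cap\tau_\omega^{-1}\cA(r,s)$. A map $F$ is \emph{exact} if $F^*(p\,d\theta)-p\,d\theta$ is exact. Tubes are placed in $\bbC^2$ by the formulas
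\begin{equation}\label{eq:coord}
I=I_0+cp,\qquad x=|I_0|^{1/2}e^{i\theta}\qquad(0<c<|I_0|).
\end{equation}
In these coordinates $T_G$ is a shift. Since $y\,dx=iI\,d\theta$, an area-preserving map of a simply connected domain containing the tube is exact as soon as it preserves the class of the $\theta$-circle.

The following statement is proved in Section \ref{sec:tubes}.

\begin{prop}\label{prop:tube}
There are absolute constants $N\in\bbN$ and $\mu_0>0$ with the following property. Let $\mu\le\mu_0$ and $\varepsilon\le\mu^N$. Let $\omega$ be holomorphic on the unit disc with $\mu\le|\omega'|\le1$, let $s\ge3+\sup|\Im\omega|$, and let $F$ be exact and holomorphic with $|F-\tau_\omega|\le\varepsilon$ on $\cA_\omega(1,s)$. Assume one of the following:

a) $|\Im\omega|\ge\mu$ on the disc.

b) $F$ commutes with an exact holomorphic map $S$ such that $|S-\tau_\nu|\le\varepsilon$ on $\cA_\nu(1,s)$, where $|\nu'|\le1$, $|\omega'\nu''-\omega''\nu'|\ge\mu$ and $s\ge3+\sup|\Im\omega|+\sup|\Im\nu|$.

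Then there are an exact holomorphic map $U$ on $\cA(3/4,s-\mu)$ with $|U-\id|\le\varepsilon^{1/2}$, and a nonconstant function $\tilde\omega$, such that $U\circ F=\tau_{\tilde\omega}\circ U$ on $\cA_\omega(1/2,s-2\mu)$. In case a), $U$ depends continuously on $F$.
\end{prop}

Since $\tilde\omega$ is nonconstant, Fourier expansion shows that a holomorphic first integral of $\tau_{\tilde\omega}$ depends on $p$ only. So the level curves of $p\circ U$ are determined by $F$. By exactness, the value of $p\circ U$ on such a curve is the period $\frac1{2\pi}\oint p\,d\theta$. Thus $p\circ U$ is an intrinsic action variable.

\begin{lem}\label{lem:sym}
Let $f$ be a non-integrable germ with irrational rotation number and nonconstant normal form $b$.

i) If a germ $S$ over $\bbC$ commutes with $f$, then $\hat\varphi S\hat\varphi^{-1}=T_{c_0+c_1b}$ for some $c_0,c_1\in\bbC$.

ii) Every holomorphic first integral of $f$ near $0$ is constant.
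\end{lem}

\begin{proof}
i) The map $\hat\varphi S\hat\varphi^{-1}$ commutes with $T_b$, hence with its semisimple part $\Lambda$. This is the simplest case of the toric conservation principle of \cite{ZungRat}. So it has the form $(xA(I),yB(I))$. Its Jacobian is $(IAB)'=1$, so $AB=1$ and the map is $T_G$ for some $G\in\bbC[[I]]$. Suppose that $G\notin\bbC+\bbC b$, that is, $b'G''-b''G'\neq0$. We will show that $f$ is integrable.

Fix a large integer $L$. After an analytic change of coordinates, $f$ and $S$ agree up to $O(|z|^L)$ with $T_{b_L}$ and $T_{G_L}$, where $b_L$ and $G_L$ are the Taylor polynomials of degree $L$. For $|I_0|=\rho$ small, use \eqref{eq:coord} with $c=\rho^2$, and put $\omega(p)=b_L(I_0+\rho^2p)$, $\nu(p)=G_L(I_0+\rho^2p)$, $s=4+|\Im G(0)|$. The conditions on $\omega$ and $\nu$ in Proposition \ref{prop:tube} b) hold with $\mu=\rho^C$, where $C$ does not depend on $L$. We may take $\varepsilon=\rho^{L/2-2}$, so the proposition applies if $L$ is large.

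We get a first integral $J=I_0+\rho^2\,p\circ U=I+O(\rho^2)$ on each of these tubes. It is the period $\frac1{2\pi i}\oint y\,dx$ along the invariant curves, so it does not change when $I_0$ varies slightly. Hence $J$ is holomorphic on a connected Reinhardt domain $\{0<|z|<r,\ 1/2<|x/y|<2\}$, where it has a Laurent expansion. Write this expansion as $J=I+\sum_{n\ge4}J_n$, with $J_n$ homogeneous of degree $n$. If the $J_k$ with $k<n$ are polynomials, then the equation $J\circ f=J$ shows that $J_n\circ\Lambda-J_n$ is a polynomial. A Laurent monomial of positive degree which is invariant under $\Lambda$ is a power of $I$, so $J_n$ is a polynomial as well. Thus the Laurent series is a power series, and it converges near $0$.

If $f$ is real, we make $J$ real by taking its real part on the real plane, in the original coordinates. By the isochore Morse lemma \cite{Vey}, there are analytic area-preserving coordinates over $\bbK$ in which $J$ is a function of $xy$. In these coordinates $f$ preserves $xy$ and commutes with its Hamiltonian flow, so it is in normal form. This is a contradiction.

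ii) A nonconstant first integral $E$ satisfies $E\circ\hat\varphi^{-1}=e(I)$ with $e$ nonconstant. The time-one maps of the Hamiltonians $E,E^2,E^3$ commute with $f$. They correspond to series $G$ proportional to $e',(e^2)',(e^3)'$. These are linearly independent, which contradicts i).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The proof has four steps. The construction used in Step 2 is carried out in Section \ref{sec:surgery}.

\medskip
\textbf{Step 1: Normalization along the separatrices.}

By R\"ussmann's theorem $b$ is not constant, say $b=2\pi\alpha+b_\ell I^\ell+\dots$ with $b_\ell\ne0$. Put $M=N(\ell+1)+4$, and let $\beta$ be the Taylor polynomial of $b$ of degree $M-1$.

\begin{lem}\label{lem:prep}
In suitable analytic area-preserving coordinates over $\bbK$, the components of $f-T_\beta$ are divisible by $I^M$.
\end{lem}

\begin{proof}
Let $\lambda=e^{2\pi i\alpha}$. The divisors $\lambda^k-\lambda^{\pm1}$, $k\ge2$, satisfy Bruno's condition. So P\"oschel's theorem \cite{Poschel} gives holomorphic curves $k_1(x)=(x,0)+\dots$ and $k_2(y)=(0,y)+\dots$ with $f(k_1(x))=k_1(\lambda x)$ and $f(k_2(y))=k_2(\lambda^{-1}y)$. In the real case we take $k_2(y)=\iota k_1(\bar y)$. Conjugation by $\psi(x,y)=k_1(x)+k_2(y)$ makes $f$ equal to $\Lambda$ on both axes.

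Write $\psi^*\Omega=(1+a)\Omega$, with $a(0)=0$. We get a vector field $V$ with divergence $a$ by assigning to the monomials $x^i$, $y^j$ and $x^iy^j$ ($i,j\ge1$) the fields $(0,x^iy)$, $(xy^j,0)$ and $x^iy^j(x,y)/(i+j+2)$. It vanishes on the axes. Moser's isotopy, generated by $-V/(1+ta)$, restores $\Omega$ and fixes the axes pointwise. All these maps are defined over $\bbK$. Now $f-\Lambda$ is divisible by $I$.

Suppose that $f=T_c\circ(\id+I^j(A,B))$ for some $j\ge1$ and some polynomial $c$ over $\bbK$. The Jacobian of the second factor is $1$. Modulo $I^j$ this gives $yA+xB\equiv0\pmod I$, and then the coefficient of $x^jy^j$ gives $A_x(0)+B_y(0)=0$. Therefore $(A,B)\equiv q\cdot(x,-y)\pmod I$ for some $q=q_1(x)+q_2(y)$. Let $E_q$ be the time-one map of the Hamiltonian $I^{j+1}q/(j+1)$. Modulo $I^{j+1}$ we have $E_q\equiv\id+I^jq\cdot(x,-y)$, and
\[
E_u\circ f\circ E_u^{-1}\equiv T_c\circ E_{q+u\circ\Lambda-u}.
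\]
Since $|\lambda^k-1|^{-1}$ grows at most exponentially, the equation $u\circ\Lambda-u=q(0)-q$ has a convergent solution $u=u_1(x)+u_2(y)$ with $u(0)=0$. As $E_{q(0)}\equiv T_{-iq(0)I^j}$, we have passed from $j$ to $j+1$. In the real case $q$ and $u$ are purely imaginary on the real plane, so reality is preserved. When $j=M$, uniqueness of the normal form gives $c=\beta$.
\end{proof}

After a dilation we may also assume that $f$ is holomorphic on $P_6$, and that $|f-\Lambda|\le|I|/100$ on $P_2$.

\medskip
\textbf{Step 2: The surgery.}

Let $4<r\le5$. An \textbf{\textit{admissible family of size}} $r$ is a family of germs $g$ over $\bbK$, depending continuously on a parameter in a compact space, with the following property. For some constants $\eta>0$, $C$ and $c<1/10$, all $g$ are holomorphic on
\[
\mathcal D=P_{r-3}\cup\{z\in P_r:|I|<\eta\}
\]
and satisfy
\begin{equation}\label{eq:adm}
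|g-T_\beta|\le C|I|^M\ \text{ on }\mathcal D,\qquad |g-\Lambda|\le c|I|\ \text{ on }P_{r-3}.
\end{equation}
The single map $f$ is admissible of size $5$. A conjugacy $\Psi$ between two members of such a family is \emph{good on $P_\varrho$}, where $\varrho<1$, if it is holomorphic there with $\sup|\Psi|<1$ and $\sup|(I\circ\Psi)/I-1|<1/2$. In a family of good conjugacies these bounds are required to be uniform.

\begin{prop}\label{prop:surgery}
Fix an admissible family of size $r$, and numbers $r'\in(4,r)$, $A>0$ and an integer $m>2M$. For every small $\rho>0$, every member $g$ and every $a\in[0,A]$, there are germs $\tilde g$ and $\Phi$ over $\bbK$ with $\tilde g=\Phi\circ g\circ\Phi^{-1}$. They depend continuously on $(g,a)$, and $\Phi=\id$ if $a=0$. The following hold uniformly as $\rho\to0$.

i) The $\tilde g$ form an admissible family of size $r'$, and $\tilde g-g\to0$ on $P_1$.

ii) $\Phi-\id$ is divisible by $I^M$, and the $(2m+1)$-jet of $\Phi$ at $0$ tends to that of $T_{aI^m}$.

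iii) For some $c'>0$ independent of $\rho$, the map $\Phi$ is holomorphic and satisfies $|\Phi-\id|\le\rho^{m-2M}$ on $\{z\in P_4:\ |\Im I|<c'\rho\ \text{ or }\ |I|>2\rho\}$.

iv) Consider a continuous family, with compact parameter space, of conjugacies $\Psi$ from $g$ to $g'$ which are good on $P_\varrho$, and let $\varrho'<\varrho$. If the same $a$ is used for $g$ and $g'$, then there is a continuous family of conjugacies $\tilde\Psi$ from $\tilde g$ to $\tilde g'$, good on $P_{\varrho'}$, and $\tilde\Psi-\Psi\to0$ there.
\end{prop}

So $\tilde g$ is very close to $g$ on a fixed domain, while the conjugacy between them has a prescribed Taylor coefficient $a$, which may be very large.

\medskip
\textbf{Step 3: Different surgeries are not conjugate by bounded maps.}

Let $\cK_n$ be the set of area-preserving holomorphic maps $P_{1/n}\to\overline{P_1}$ which fix $0$. If $\bbK=\bbR$, add to it all holomorphic maps $\Psi:P_{1/n}\to\overline{P_1}$ which fix $0$, commute with $\iota$, and satisfy $|\det D\Psi(0)|\ge1/n$. The set $\cK_n$ is compact, and each conjugacy allowed in Theorem \ref{thm:main} iii) belongs to $\cK_n$ for all large $n$.

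\begin{lem}\label{lem:sep}
Suppose that the members of an admissible family have the form $g=H\circ f\circ H^{-1}$, for a continuous family of germs $H$ over $\bbK$ tangent to the identity. Given $m$ and $n$, there is a constant $C_0$ with the following property. For every $A$ and all sufficiently small $\rho$, if the maps $\tilde g$ and $\tilde g'$ obtained from $(g,a)$ and $(g',a')$ are conjugate by an element of $\cK_n$, then $|a-a'|\le C_0$.
\end{lem}

\begin{proof}
Let $\Psi$ be such a conjugacy. Its linear part commutes with $\Lambda$, so it is diagonal. We first check that $\Psi$ preserves area when $\bbK=\bbR$. Its Jacobian is a first integral of $\tilde g$, which is conjugate to $f$. By Lemma \ref{lem:sym} ii) it is a constant $j$, and $j>0$ if $\Psi$ is real. Invariance of the normal form gives $b(jI)=b(I)$, so $j=1$.

The germ $S=H'^{-1}\Phi'^{-1}\Psi\Phi H$ commutes with $f$. By Lemma \ref{lem:sym} i), the $(2m+1)$-jet of $\hat\varphi S\hat\varphi^{-1}$ lies in the set of jets of the maps $T_{c_0+c_1b}$. This set is closed in the group of invertible jets.

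Take any sequence of such data with $\rho\to0$. Passing to a subsequence, we may assume that $\Psi,H,H',a,a'$ converge, and we use the same letters for the limits. The jet of $T_{aI^m}$ is $\id+iaI^m(x,-y)$. It is central in the group of $(2m+1)$-jets with diagonal linear part of determinant one. So Proposition \ref{prop:surgery} ii) gives, in the limit, an equality of jets
\[
\hat\varphi H'^{-1}\Psi H\hat\varphi^{-1}=T_Q,\qquad Q=c_0+c_1b-(a-a')I^m .
\]
The left side lies in a compact set of invertible jets which does not depend on $A$. Hence the coefficients $Q_\ell=c_1b_\ell$ and $Q_m=c_1b_m-(a-a')$ are bounded independently of $A$. Since $b_\ell\neq0$, so is $|a-a'|$. Any $C_0$ larger than this bound has the required property.
\end{proof}

\textbf{Step 4: Infinitely many surgeries.}

We construct admissible families $g^n_t=H^n_t\circ f\circ(H^n_t)^{-1}$ of size $4+2^{-n}$, depending only on $t_1,\dots,t_n$, together with numbers $e_n,\varrho_n>0$. Start with $g^0=f$, $H^0=\id$, $\varrho_0=1/4$ and a small $e_0$. At stage $n$, take $m=2M+n+1$, the constant $C_0$ of Lemma \ref{lem:sep}, and $A>nC_0$. Apply Proposition \ref{prop:surgery} to $g^{n-1}_t$ with $a=At_n$. Call the result $g^n_t$, and put $H^n_t=\Phi\circ H^{n-1}_t$. We choose $\rho=\rho_n\le2^{-n}$ so small that the following hold.

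a) If $|t_n-t'_n|\ge1/n$, then no element of $\cK_n$ conjugates $g^n_t$ to $g^n_{t'}$.

b) $|g^n_t-g^{n-1}_t|\le2^{-n}\min(e_0,\dots,e_{n-1})$ on $P_1$.

c) If $\bbK=\bbR$, then $\|H^n_t-H^{n-1}_t\|_{C^n}\le2^{-n}e_0$ on the real disc $|x|\le2$. This is possible because Proposition \ref{prop:surgery} iii) and Cauchy's estimates give $\|\Phi-\id\|_{C^n}=O(\rho)$ on the real disc $|x|\le3$.

d) If $k<n$ and $t_j=t'_j$ for $k<j\le n$, then $g^n_t$ is conjugate to $g^n_{t'}$ by a map $\Psi^{k,n}_{t,t'}$ which is good on the polydisc of radius $(1+2^{k-n})\varrho_k$, and differs there from $\Psi^{k,n-1}_{t,t'}$ by at most $2^{-n}$. This is possible by Proposition \ref{prop:surgery} iv).

To finish stage $n$, choose $\varrho_n$ so that the maps $\Psi^{n,n}_{t,t'}=H^n_{t'}\circ(H^n_t)^{-1}$ are good on $P_{2\varrho_n}$. Also choose $e_n$ so that a) remains true for any germs which are $e_n$-close to $g^n_t$ and $g^n_{t'}$ on $P_1$. Such an $e_n$ exists by compactness of $\cK_n$ and of the set of parameters.

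By b), $g^n_t$ converges on $P=P_1$, uniformly in $t$, to a map $f_t$ which is $e_n$-close to $g^n_t$ for every $n$. All $g^n_t$ have normal form $b$, hence so does $f_t$. If $f_t$ and $f_{t'}$ are analytically conjugate, then a) gives $|t_n-t'_n|<1/n$ for all large $n$. This proves iii). If $t_j=t'_j$ for all $j>k$, then by d) the maps $\Psi^{k,n}_{t,t'}$ converge on $P_{\varrho_k}$ to a conjugacy. This proves ii).

Finally let $\bbK=\bbR$. By c), $H^n_t$ converges to an area-preserving $C^\infty$ diffeomorphism $H_t$ close to the identity. The relation $H^n_t\circ f=g^n_t\circ H^n_t$ holds on the real disc $|x|<1/2$ by analytic continuation, so $H_t\circ f=f_t\circ H_t$ there. The $n$-th map $\Phi$ is holomorphic and $\rho_n$-close to the identity on $\{z\in P_4:|I|>2\rho_n\}$. So near any real point other than $0$, the sequence $H^n_t$ converges uniformly on a complex neighborhood. This proves i) and the theorem. \qed

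\begin{proof}[Proof of Corollary \ref{cor:moduli}]
Let $j:\bbN\to\bbN$ take every value infinitely often. By iii), the germs $f_t$ with $t_n=u_{j(n)}$, $u\in[0,1]^{\bbN}$, are pairwise non-conjugate. Give $[0,1]^{\bbN}$ the product Lebesgue measure. By ii) and Kolmogorov's zero-one law, a Borel conjugacy invariant of $f_t$ is constant almost everywhere. By iii), each conjugacy class has measure zero. So the invariant is not complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rigid}]
For constant $b$ this is R\"ussmann's theorem. Otherwise, by Theorem \ref{thm:main}, it is enough to find one non-integrable germ with normal form $b$. We may assume that the given germ is integrable, so that $b$ converges. In the spirit of \cite{Bruno,PM}, consider
\[
h_c(x,y)=T_b\big(x,\ y+cx^2/(1-x)\big),\qquad c\in\bbC .
\]
The conjugates $D^{-1}h_cD$, with $D=\mathrm{diag}(s,1/s)$, tend to $T_b$ as $s\to0$. So $h_c$ has normal form $b$. The part of degree $n$ of its formal action $J_c=I\circ\hat\varphi_c$ is a polynomial of degree at most $n$ in $c$. Suppose that all $J_c$ converge. By Baire's theorem and Bernstein's inequality they converge uniformly for $|c|\le1$ on a fixed polydisc, so $\dot J=\partial_cJ_c|_{c=0}$ converges. It satisfies $\dot J\circ T_b-\dot J=-x^3/(1-x)$. Hence the functions $(1-e^{ikb(I)})^{-1}$, $k\ge3$, are holomorphic on a common disc. This is impossible, because the open map $b$ takes values in $2\pi\mathbb Q$ on this disc.
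\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
Let $o$ be the periodic point, $q$ its period, and $f$ the germ of $F^q$ at $o$. Take $H_t\circ F^{-j}$ as a chart at $F^j(o)$ for $0\le j<q$, and keep the old charts away from this orbit. Since $H_t$ is analytic outside $o$, this defines a new analytic structure on the same smooth surface, for which $F$ and the area form are analytic. The analytic structure of a symplectic manifold is unique up to symplectomorphism \cite{KutLoose}. So we get an analytic diffeomorphism $F_t$ of the original surface, smoothly conjugate to $F$, with return map $f_t$ at a periodic point. A diffeomorphism has only countably many irrationally elliptic periodic points. By Theorem \ref{thm:main} iii), the $F_t$ therefore fall into continuum many analytic classes.
\end{proof}

\section{Torus actions on tubes}\label{sec:tubes}

We prove Proposition \ref{prop:tube} by a rapidly convergent iteration. Case a) is of a standard kind, since non-real frequencies produce no small divisors (compare \cite{Risler}). In case b) we use the commutation relation, as Moser did in \cite{Moser90}. At common resonances of $F$ and $S$ the linearized relation is not enough, and we have to use its quadratic terms.

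We describe one step, with a loss $\sigma\le\mu$ of width. Put $K=\sigma^{-1}\log(1/\varepsilon)$. In this section $O(\eta)$ denotes a quantity bounded by $(K/\mu)^C\eta$, with $C$ an absolute constant. We assume that $\varepsilon$ is smaller than a large fixed power of $\mu/K$. We shrink $r$ and $s$ by $\sigma$ a bounded number of times without changing notation, so Cauchy's estimates cost a factor $O(1)$. The bounds on $\omega$ and $\nu$ are allowed to hold up to a factor $2$.

\medskip
\emph{Fourier estimates.} Write $q=\sum q_k(p)e^{ik\theta}$ and $m^\omega_k(p)=\max(1,|e^{ik\omega(p)}|)$. The supremum of $|e^{ik\theta}|$ on the fiber of $\cA_\omega$ over $p$ is $e^{|k|s}/m^\omega_k$. Hence, up to shrinking,
\begin{equation}\label{eq:fourier}
q=O(\eta)\ \text{on }\cA_\omega\iff q_k=O(\eta)\,e^{-|k|s}m^\omega_k\ \text{ for all }k .
\end{equation}
On $\cA_\nu\cap\tau_\omega^{-1}\cA_\nu$ the same holds with the weight $m^\omega_km^\nu_k$.

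\begin{lem}\label{lem:div}
Let $\nu$ be as in b), or let $\nu=0$. If $q$ is holomorphic on $\cA_\nu$ and $q\circ\tau_\omega-q=O(\eta)$ on $\cA_\nu\cap\tau_\omega^{-1}\cA_\nu$, then $q-q_0=O(\eta)$ on $\cA_\nu$.
\end{lem}

\begin{proof}
We have $(e^{ik\omega}-1)q_k=O(\eta)e^{-|k|s}m^\omega_km^\nu_k$. Fix $p$ and $k\ne0$, and let $\delta=c\sigma\mu/|k|$ with $c$ a small absolute constant. On the disc of radius $\delta$ about $p$, the derivative $\omega'$ varies by less than $\mu/100$. So $k\omega$ maps the circles of radii $\delta/4$ and $\delta$ to two small curves at a distance at least $c\sigma\mu^2/4$ from each other. One of these curves stays at a distance at least $c\sigma\mu^2/8$ from $2\pi\bbZ$. On the corresponding circle $m^\omega_k/|e^{ik\omega}-1|=O(1)$. As $m^\nu_k$ varies by a bounded factor on the disc, the maximum principle gives $q_k(p)=O(\eta)e^{-|k|s}m^\nu_k(p)$.
\end{proof}

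We will use exactness in two ways. Let $(p+v,\ \theta+\omega+\chi)$ be an exact map with $v,\chi=O(\varepsilon)$. Integration over a $\theta$-circle gives $\oint v\,d\theta=-\oint v\,d\chi$. The Jacobian condition reads $(1+v_p)(1+\chi_\theta)-v_\theta(\omega'+\chi_p)=1$. Therefore
\begin{equation}\label{eq:exact}
v_0=O(\varepsilon^2),\qquad\text{and}\qquad v=O(\eta)\ \Longrightarrow\ \chi-\chi_0=O(\eta).
\end{equation}

From now on $v=p\circ F-p$, and in case b) $w=p\circ S-p$. The $p$-component of the commutation relation is
\begin{equation}\label{eq:comm}
v\circ S-v=w\circ F-w .
\end{equation}

\begin{lem}\label{lem:res}
In case b), if $1\le k\le K$ and $e^{ik\omega(p_*)}=1$, then $v_{\pm k}(p_*)=O(\varepsilon^{5/4})e^{-ks}$.
\end{lem}

\begin{proof}
Note that $\omega(p_*)$ is real. Suppose first that $\operatorname{dist}(k\nu(p_*),2\pi\bbZ)\ge\varepsilon^{3/4}$. By \eqref{eq:comm}, we have $v\circ\tau_\nu-v=w\circ\tau_\omega-w+O(\varepsilon^2)$ on the fiber of $\cA_\nu$ over $p_*$. So at $p_*$,
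\[
(e^{\pm ik\nu}-1)v_{\pm k}=O(\varepsilon^2)e^{-ks}m^\nu_{\pm k},
\]
and the claim follows.

Now suppose that this distance is less than $\varepsilon^{3/4}$. Over the disc $|p-p_*|<\sigma/(10k)$, the iterates $g=F^k$ and $h=S^k$ are defined, commute, and are $O(\varepsilon)$-close to $\tau_{k\omega}$ and $\tau_{k\nu}$. Let $\zeta=\theta\circ g-\theta$, with the determination $\zeta=k\omega(p)-k\omega(p_*)+O(\varepsilon)$. We use $(\zeta,\theta)$ as coordinates, for $|\zeta|$ less than a small multiple of $\sigma\mu$. Then
\[
g=(\zeta+E,\ \theta+\zeta),\qquad h=(\zeta+Z,\ \theta+Y),\qquad Y=Y^*(\zeta)+\tilde Y,
\]
where $E,Z,\tilde Y=O(\varepsilon)$. Here $Y^*=c_0+c_1\zeta+c_2\zeta^2+\dots$ is $k\nu$, expressed as a function of $k\omega-k\omega(p_*)$ and reduced modulo $2\pi$. So $|c_0|<\varepsilon^{3/4}$ and $c_2=(\omega'\nu''-\omega''\nu')/(2k\omega'^3)$, evaluated at $p_*$. In particular $c_1$, $c_2$ and $1/c_2$ are $O(1)$.

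Write $E=V(\theta)+E_1(\theta)\zeta+\dots$ and $Y_0(\theta)=Y(0,\theta)=O(\varepsilon^{3/4})$. On the curve $\zeta=0$ we have $p=p_*+O(\varepsilon)$, and $g$ does not change $\theta$. Hence
\begin{equation}\label{eq:V}
V(\theta)=k\omega'(p_*)\sum_{j=0}^{k-1}v\big(p_*,\theta+j\omega(p_*)\big)+O(\varepsilon^2).
\end{equation}
By \eqref{eq:exact} the mean of $V$ is $O(\varepsilon^2)$. Taking Fourier coefficients of order $\pm k$ in \eqref{eq:V}, we see that it suffices to prove $V=O(\varepsilon^{5/4})$.

The two components of $g\circ h=h\circ g$ give
\begin{equation}\label{eq:second}
Z=Y\circ g-Y,\qquad E\circ h-E=Y\circ g^2-2\,Y\circ g+Y .
\end{equation}
We expand the second identity in two ways. Put $Dq=q(\zeta,\theta+\zeta)-q(\zeta,\theta)$. To first order, after neglecting $c_0$, it reads
\[
E(\zeta,\theta+Y^*(\zeta)-c_0)-E(\zeta,\theta)=(Y^*)'(\zeta)\,DE+D^2\tilde Y+O(\varepsilon^{7/4}).
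\]
The coefficients of $\zeta^2$ give
\[
c_2V'+\tfrac12c_1^2V''+c_1E_1'=2c_2V'+\tfrac12c_1V''+c_1E_1'+Y_0''+O(\varepsilon^{7/4}).
\]
Put $X=Y_0-\frac12(c_1^2-c_1)V=O(\varepsilon^{3/4})$. Then $(X'+c_2V)'=O(\varepsilon^{7/4})$. Since the mean of $V$ is $O(\varepsilon^2)$, we get
\begin{equation}\label{eq:lin}
V=-X'/c_2+O(\varepsilon^{7/4}).
\end{equation}

Next we evaluate \eqref{eq:second} at $\zeta=0$, to second order. We have $g(0,\theta)=(V,\theta)$, $g^2(0,\theta)=(2V+E_1V+O(\varepsilon^3),\ \theta+V)$, and $Z=c_1V+O(\varepsilon^2)$. Therefore
\begin{align*}
E\circ h-E&=Y_0V'+c_1E_1V+O(\varepsilon^{5/2}),\\
Y\circ g^2-2\,Y\circ g+Y&=Y_0'V+c_1E_1V+2c_2V^2+O(\varepsilon^3).
\end{align*}
As $Y_0'V-Y_0V'=X'V-XV'$, it follows that $X'V-XV'+2c_2V^2=O(\varepsilon^{5/2})$. Substituting \eqref{eq:lin}, we obtain $(X^2)''=O(\varepsilon^{5/2})$.

By periodicity there are a constant $\gamma$ and a number $B=O(\varepsilon^{5/2})$, $B\ge\varepsilon^{5/2}$, such that $|X^2-\gamma|\le B$. If $|\gamma|\le2B$, then $X=O(\varepsilon^{5/4})$, so $X'=O(\varepsilon^{5/4})$. Otherwise $|X|^2\ge B$, and again $X'=(X^2)'/(2X)=O(\varepsilon^{5/4})$. By \eqref{eq:lin}, $V=O(\varepsilon^{5/4})$.
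\end{proof}

\emph{One step of the iteration.} For $0<|k|\le K$ put
\[
R_k(p)=\sum_{p_*}v_k(p_*)\,\frac{e^{ik\omega(p)}-1}{ik\omega'(p_*)(p-p_*)},
\]
where $p_*$ runs over the zeros of $e^{ik\omega}-1$ in the shrunken disc. In case a) the sum is empty. In case b) it has $O(1)$ terms, because the zeros are $\delta$-separated, with $\delta$ as in the proof of Lemma \ref{lem:div}. Each fraction is $O(1)m^\omega_k(p)$, as one sees by treating $|p-p_*|\le1/|k|$ and $|p-p_*|\ge1/|k|$ separately. By Lemma \ref{lem:res} and \eqref{eq:fourier}, $R=\sum R_ke^{ik\theta}$ is $O(\varepsilon^{5/4})$ on $\cA_\omega$.

Since $R_k=v_k$ at each $p_*$, the function
\[
u=\sum_{0<|k|\le K}\frac{R_k-v_k}{e^{ik\omega}-1}\,e^{ik\theta}
\]
is holomorphic. The mean of $v$ and the sum of its harmonics with $|k|>K$ are $O(\varepsilon^2)$. So $u\circ\tau_\omega-u=-v+O(\varepsilon^{5/4})$ on $\cA_\omega$, and Lemma \ref{lem:div} with $\nu=0$ gives $u=O(\varepsilon)$ on $\cA$.

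Let $W$ be the primitive of $u$ in $\theta$ with mean zero, and let $U$ be the time-one map of $\dot p=W_\theta$, $\dot\theta=-W_p$. It is exact, $U=\id+O(\varepsilon)$, and $p\circ U=p+u+O(\varepsilon^2)$. The map $F_+=UFU^{-1}$ is $O(\varepsilon)$-close to $\tau_\omega$ on $\cA_\omega$, and $v_+=p\circ F_+-p=O(\varepsilon^{5/4})$. By \eqref{eq:exact},
\[
F_+=\tau_{\omega_+}+O(\varepsilon^{5/4}),\qquad\omega_+=\omega+O(\varepsilon).
\]

In case b), let $S_+=USU^{-1}$ and $w_+=p\circ S_+-p=O(\varepsilon)$. Relation \eqref{eq:comm} for $F_+$ and $S_+$ gives $w_+\circ\tau_\omega-w_+=O(\varepsilon^{5/4})$ on $\cA_\nu\cap\tau_\omega^{-1}\cA_\nu$. Lemma \ref{lem:div} and \eqref{eq:exact} then give $w_+=O(\varepsilon^{5/4})$ and $S_+=\tau_{\nu_+}+O(\varepsilon^{5/4})$, with $\nu_+=\nu+O(\varepsilon)$. After one more shrinking, these estimates hold on $\cA_{\omega_+}$ and $\cA_{\nu_+}$.

\medskip
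\emph{Convergence.} Repeat this step with $\sigma_j=2^{-j}\mu^2$ and $\varepsilon_j=\varepsilon^{(9/8)^j}$. Then $K_j/\mu=(9/4)^j\mu^{-3}\log(1/\varepsilon)$. Given $C$, we have $(K_j/\mu)^C\le\varepsilon_j^{-1/8}$ for all $j$ if $N$ is large. So each step is legitimate and produces an error at most $\varepsilon_{j+1}$. For $\mu_0$ small, the total loss of width is less than $\mu$. The corrections to the coordinates, and to $\omega,\nu$ and their first two derivatives, add up to less than $\varepsilon^{1/2}$. The composition of the maps $U$ therefore converges to the required conjugacy, and the limit frequency is nonconstant. In case a) every operation is continuous in $F$. This proves Proposition \ref{prop:tube}. \qed

\section{Construction of the surgery}\label{sec:surgery}

We now prove Proposition \ref{prop:surgery}. In this section $O(\cdot)$ has its usual meaning. Constants may depend on the admissible family and on $r',m,A$, but not on $\rho$.

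Fix radii $r'<r_4<r_3<r_2<r_1<r$. Choose a non-real $\xi$ with $|\xi|=1$ such that $b_\ell\xi^\ell$ and $b_\ell\bar\xi^\ell$ are not real. Choose $\kappa\in(0,|\Im\xi|/2)$ so small that $(1+\kappa)r_1<r$, $r_2<(1-\kappa)r_1$, and $\Im(b_\ell u^\ell)\ne0$ on the closed discs of radius $\kappa$ about $\xi$ and $\bar\xi$. Put
\[
\Delta(z)=\kappa^{-1}\operatorname{dist}\big(I/\rho,\{\xi,\bar\xi\}\big).
\]
The set $\{\Delta<1\}$ consists of two thin tubes which cross the whole polydisc and miss the real plane.

\medskip
\emph{A symmetry of the tubes.} On the first tube use \eqref{eq:coord} with $I_0=\rho\xi$ and $c=\kappa\rho$, and define $s$ by $\rho^{1/2}e^s=r_1$. Then $\cA(1,s)\subset\mathcal D$, and $|x|>\rho/r_1$ there. By \eqref{eq:adm}, $g=\tau_\omega+O(\rho^{M-1})$ with $\omega(p)=\beta(\rho\xi+\kappa\rho p)$. The map $g$ is exact because $\mathcal D$ is star-shaped. By the choice of $M$, Proposition \ref{prop:tube} a) applies with $\mu=\rho^{\ell+1}$ and $\varepsilon=\rho^{M-2}$. It gives a map $U$ with $|U-\id|\le\rho$ which conjugates $g$ to a shift. The set $\{z\in P_{r_2}:|p|<2/5\}$ is at a distance bounded below from the boundary of $\cA_\omega(1/2,s-2\mu)$. So the derivatives of $U-\id$ are also $O(\rho)$ near this set.

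Consider the rational function with real coefficients
\[
G(I)=aI^m\Big(1-\frac I{\rho\xi}\Big)^{-m}\Big(1-\frac I{\rho\bar\xi}\Big)^{-m}.
\]
It is $O(\rho^m)$ where $\Delta\ge1/10$. On the part of the first tube where $z\in P_{r_2}$ and $1/8<\Delta<3/8$, define $\gamma=U^{-1}\circ T_G\circ U$. Define $\gamma$ on the second tube in the same way if $\bbK=\bbC$, and by $\iota\gamma\iota$ if $\bbK=\bbR$. Then $\gamma$ preserves area. It commutes with $g$, because shifts commute. From the bounds on $U-\id$, on $G$ and on their derivatives in $(p,\theta)$, we get $T_G\circ U-U\circ T_G=O(\rho^{m+1})$. The map $(p,\theta)\mapsto(x,y)$ has bounded derivative, so
\begin{equation}\label{eq:gamma}
\gamma\circ T_G^{-1}=\id+O(\rho^{m+1})
\end{equation}
in the coordinates $(x,y)$ as well.

\medskip
\emph{Splitting the gluing map.} The next lemma is a version of Cartan's lemma for compositions (compare \cite{Forstneric}). We need its dependence on $\rho$, so we give the proof.

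\begin{lem}\label{lem:split}
Let $\chi$ be holomorphic on $\{z\in P_{r''}:1/7<\Delta<5/14\}$, where $r''\in(r_3,r_2)$ is fixed, and suppose that $|\chi-\id|\le\varepsilon\le\rho^{M+3}$. For small $\rho$ there are holomorphic maps $\Phi_0$ on $\{z\in P_{r_3}:\Delta>1/6\}$ and $\Phi_1$ on $\{z\in P_{r_3}:\Delta<1/3\}$ such that
\[
\Phi_0=\Phi_1\circ\chi\ \text{ where both sides are defined},\qquad|\Phi_i-\id|\le C\varepsilon\,|I/\rho|^{M+1}.
\]
They depend continuously on $\chi$, and they are real if $\chi$ is real.
\end{lem}

\begin{proof}
Expanding under the circle action, we write a component of $\chi-\id$ as
\[
\sum_{k\ge0}x^kc_k(I)+\sum_{k>0}y^kc_{-k}(I),\qquad|c_k|\le\varepsilon\,(r'')^{-|k|}.
\]
The $c_k$ are holomorphic on two annuli in the variable $I/\rho$. By Cauchy's formula, $(\rho/I)^{M+1}c_k$ is the difference of a bounded holomorphic function outside the two inner discs and a holomorphic function on the two outer discs. Multiply back by $(I/\rho)^{M+1}$ and sum over $k$. After shrinking the radius and the bounds on $\Delta$ by $\sigma$, we get $\chi-\id=u_0-u_1$. Here $u_0$ is defined on the outer region, $u_1$ is defined on the tubes, and
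\[
|u_i|\le C\sigma^{-2}\varepsilon\,|I/\rho|^{M+1}.
\]
In the real case we average these maps with their conjugates under $\iota$.

A further shrinking by $\sigma$ leaves a margin of at least a constant times $\sigma\rho$ in the variable $z$. So $\chi_+=(\id+u_1)\circ\chi\circ(\id+u_0)^{-1}$ satisfies $|\chi_+-\id|\le C\sigma^{-5}\rho^{-1}\varepsilon^2$. Iterate with $\sigma_j=2^{-j}\sigma_0$, for a small fixed $\sigma_0$. For small $\rho$ the errors satisfy $\varepsilon_j\le2^{-10j}\varepsilon$. The displacements at step $j$ are $O(\sigma_j^{-2}\varepsilon_j\rho^{-M-1})$, which is much less than $\sigma_j\rho$. Together they change $I$ by a factor $1+o(1)$. So the compositions of the maps $\id+u_i$ converge to maps $\Phi_i$ with the stated properties.
\end{proof}

\emph{The new map.} By \eqref{eq:gamma}, the lemma applies to $\chi=\gamma\circ T_G^{-1}$ with $\varepsilon=O(\rho^{m+1})$. Put $\Phi_2=\Phi_0\circ T_G$, so that $\Phi_2=\Phi_1\circ\gamma$ on the overlap. Both $\Phi_1$ and $\Phi_2$ are $O(\rho^{m-M})$-close to the identity, and this is much less than $\rho$. Hence their inverses are defined on the parts $\{\Delta<3/10\}$ and $\{\Delta>1/5\}$ of $P_{r_4}$, respectively.

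Since $\gamma$ preserves area, the forms $(\Phi_1)_*\Omega$ and $(\Phi_2)_*\Omega$ agree on the overlap. They define a form $(1+j)\Omega$ on $P_{r_4}$, with $j=O(\rho^{m-M-1})$. Near the axes $\Phi_2-\id$ is divisible by $I^{M+1}$, so $j$ is divisible by $I^M$. Apply Moser's isotopy with the radial field $z\int_0^1t\,j(tz)\,dt$, whose divergence is $j$. On a slightly smaller polydisc we get a map $\Theta$ over $\bbK$ with $\Theta_*((1+j)\Omega)=\Omega$, such that $\Theta-\id$ is $O(\rho^{m-M-1})$ and is divisible by $I^M$. The maps $\Phi=\Theta\circ\Phi_2$ and $\Phi_{\rm in}=\Theta\circ\Phi_1$ preserve area. Define
\[
\tilde g=\Phi\circ g\circ\Phi^{-1}\ \text{ where }\Delta>0.22,\qquad
\tilde g=\Phi_{\rm in}\circ g\circ\Phi_{\rm in}^{-1}\ \text{ where }\Delta<0.28 .
\]

Let us check that these compositions are defined on a fixed neighborhood of the closure of $\mathcal D'=P_{r'-3}\cup\{z\in P_{r'}:|I|<\eta'\}$, for a small fixed $\eta'$. By \eqref{eq:adm}, $g$ maps such a neighborhood well inside $P_{r_4}$, and $|I\circ g-I|\le|I|/2$ on it. If $|I|\le4\rho$, then $I\circ g-I=O(\rho^M)$, so $g$ changes $\Delta$ by $o(1)$. If $|I|>4\rho$, then $|I\circ g|>2\rho$, so $\Delta\circ g>1$. Thus each formula makes sense. The two formulas agree on the overlap because $\gamma$ commutes with $g$. All constructions are continuous in $(g,a)$ and trivial for $a=0$.

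\medskip
\emph{Proof of i)--iii).} The difference $\tilde g-g$ is divisible by $I^M$, and tends to $0$ on a fixed neighborhood of $\overline{\mathcal D'}$. The set $\mathcal D'$ is a union of polydiscs centered at $0$. So the maximum principle shows that $(\tilde g-g)/I^M\to0$ on $\mathcal D'$, and this gives i).

We have $\Phi=\Theta\circ\Phi_0\circ T_G$. The $(2m+1)$-jet of $T_G$ equals that of $T_{aI^m}$, and $\Theta\to\id$ on a fixed polydisc. On the polydisc of radius $\rho^{1/2}/2$ we have $\Phi_0-\id=O(\rho^{m+1})$, so the Taylor coefficients of $\Phi_0-\id$ of order at most $2m+1$ are $O(\rho^{1/2})$. This gives ii).

The set in iii), with $c'=|\Im\xi|/2$, lies in $\{\Delta>1\}$. There $\Phi-\id=O(\rho^{m-M-1})$, which gives iii).

\medskip
\emph{Proof of iv).} Write $I\circ\Psi=eI$, with $|e-1|<1/2$. Both $g$ and $g'$ equal $\Lambda$ on the axes and preserve $I$ modulo $I^2$. So the relation $\Psi g=g'\Psi$ gives $e\circ\Lambda=e$ on the axes, whence $e=e(0)=\det D\Psi(0)=1$ on them. Thus $I\circ\Psi=I+O(I^2)$. As in the case of $g$, it follows that $\Psi$ changes $\Delta$ by $o(1)$ where $|I|\le4\rho$, and that $\Delta\circ\Psi>1$ elsewhere.

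Let $U$ and $U'$ be the normalizations of $g$ and $g'$ on a tube. On the part of this tube which lies in a polydisc slightly smaller than $P_\varrho$, the map $\Sigma=U'\circ\Psi\circ U^{-1}$ conjugates one nonconstant shift to another. Hence $p\circ\Sigma$ is a function of $p$. Since $x\circ\Psi$ is $x$ times a unit, $\Sigma$ preserves the class of the $\theta$-circle and is exact. So $p\circ\Sigma=p$. Being area-preserving, $\Sigma$ is then a shift, and it commutes with $T_G$. This means that $\Psi\circ\gamma=\gamma'\circ\Psi$. In the real case the relation on the second tube follows by symmetry.

Consequently the maps $\Phi'\circ\Psi\circ\Phi^{-1}$ and $\Phi'_{\rm in}\circ\Psi\circ\Phi_{\rm in}^{-1}$ agree on the overlap. They define a conjugacy $\tilde\Psi$ from $\tilde g$ to $\tilde g'$ on a fixed polydisc larger than $P_{\varrho'}$. The difference $\tilde\Psi-\Psi$ is divisible by $I$ and tends to $0$, so $\tilde\Psi$ is good on $P_{\varrho'}$ for small $\rho$. \qed

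\section{Final remarks}

The Bruno condition was used only in Step 1, to exclude constant $b$ and to normalize $f$ along the two complex separatrices. It guarantees that the tubes have a length independent of $\rho$. We do not know whether Theorem \ref{thm:main} holds for all irrational rotation numbers. Corollary \ref{cor:rigid} is stated over $\bbC$ only, because the germs $h_c$ in its proof are not real.

Our method is specific to dimension two. In higher dimension one expects every tube around a complex hypersurface to cross resonances, where the associated torus action is not realized by true symmetries. It would be interesting to know whether a generic analytic symplectic germ in dimension at least four, with Diophantine frequencies, is determined by its divergent normal form.

\end{document}
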